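\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}

\title{Hardy's exponent in the Weyl law for a family of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the spectral analogues of the circle and sphere conjectures for
explicit real analytic metrics: the remainder in Weyl's law is
$O(\lambda^{1/2+\epsilon})$ on $\Sp^2$ and $O(\lambda^{1+\epsilon})$ on
$\Sp^3$. The same construction gives $O(\lambda^{d-2+\epsilon})$ on $\Sp^d$
for every $d\geq3$. For rational values of the parameters these exponents
are sharp, and for $d\geq 3$ we find the maximal order of the remainder.
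\end{abstract}

\maketitle

\section{Introduction and statement of the result}

Hardy's conjecture \cite{Ha} on lattice points in a disc is a statement
about the spectrum of a flat torus. If $\lambda_j^2$ are the eigenvalues of
the Laplacian on a closed Riemannian manifold $(X,g)$ of dimension $d$, and
$\omega_d$ is the volume of the unit ball in $\R^d$, we write
\[
N(\lambda)=\#\{j:\lambda_j\leq\lambda\}
=(2\pi)^{-d}\omega_d\operatorname{Vol}(X)\,\lambda^d+R(\lambda).
\]
The bound $R(\lambda)=O(\lambda^{d-1})$ always holds \cite{Ho}, and it is
attained by round spheres. The conjecture says that
$R(\lambda)=O(\lambda^{1/2+\epsilon})$ for $\R^2/\Z^2$. Its companion, the
sphere problem, asks for $O(\lambda^{1+\epsilon})$ on $\R^3/\Z^3$. Both are
open. Huxley \cite{Hu} reached the exponent $131/208$ in the first and
Heath-Brown \cite{HB} reached $21/16$ in the second; see \cite{LY},
\cite{CGZZ} and \cite{BK} for more recent work.

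Hardy's exponent is expected for many other integrable surfaces; see
\cite[Remark 1.3.4]{La} for the case of Liouville tori. Bleher \cite{Bl}
showed that $\lambda^{-1/2}R(\lambda)$ has a limit distribution for a class
of surfaces of revolution. The pointwise bound $O(\lambda^{2/3})$ is known
for generic convex surfaces of revolution (Colin de Verdi\`ere \cite{CdV})
and for nondegenerate Liouville tori (Lapointe \cite{La}). In negative
curvature, where the generic remainder should be much smaller, the general
bound has been improved only by a logarithm (B\'erard \cite{Be}). This leaves
a basic existence problem. Is there any smooth closed surface with
$R(\lambda)=O(\lambda^{1/2+\epsilon})$, or any closed three-manifold with
$R(\lambda)=O(\lambda^{1+\epsilon})$? To our knowledge no example has been
found, flat (see \cite{Hol}) or otherwise, nor one which goes below the
exponents known in the circle and sphere problems. We answer both questions
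in the affirmative.

To describe the examples we write
\[
\Sp^d=\{(x,y)\in\R^2\times\R^{d-1}:|x|^2+|y|^2=1\},\qquad z=|x|^2,
\]
and for $\alpha,\beta>0$ we put
\begin{equation}\label{eq:g}
g_{\alpha,\beta}=\alpha^2|dx|^2+\beta^2|dy|^2-\tfrac14(\alpha-\beta)^2dz^2 .
\end{equation}
This is a real analytic metric (see Sect.~2). It is round for
$\alpha=\beta$, and hence positively curved when $\beta/\alpha$ is near $1$.
The losses in our estimates are measured by
\[
D(\lambda)=2^{\log\lambda/\log\log\lambda}=O_\epsilon(\lambda^\epsilon),
\]
the function which gives the maximal order of the number of divisors of an
integer \cite[Theorem 317]{HW}.

\begin{thm}
Let $X=\Sp^d$ carry the metric $g_{\alpha,\beta}$ with $\alpha\neq\beta$.
Then, as $\lambda\to\infty$,
\begin{equation}\label{eq:upper}
|R(\lambda)|\leq
\begin{cases}
\lambda^{1/2}D(\lambda)^{1/2+o(1)},& d=2,\\
\lambda^{d-2}D(\lambda)^{1+o(1)},& d\geq3.
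\end{cases}
\end{equation}
If in addition $\alpha/\beta$ is rational, then
\begin{equation}\label{eq:lower}
\limsup_{\lambda\to\infty}\frac{|R(\lambda)|}{\lambda^{1/2}}>0\quad(d=2),
\qquad
\limsup_{\lambda\to\infty}
\frac{\log(\lambda^{2-d}|R(\lambda)|)}{\log D(\lambda)}=1\quad(d\geq3).
\end{equation}
For $d=2$ the same conclusions hold for every metric in the infinite
dimensional family \eqref{eq:odd} below.
\end{thm}

Thus in every dimension the round metric is a limit of metrics whose
remainder has exactly the exponent conjectured ($d=2,3$) or known ($d\geq4$)
for $\R^d/\Z^d$. By \eqref{eq:lower}, for $d\geq3$ the factor
$\lambda^\epsilon$ cannot in general be replaced by a power of $\log\lambda$.
The Theorem gives no information about flat tori. Its main cases are $d=2$
and $d=3$. For $d\geq4$ flat tori already do as well or better \cite{Go},
\cite{Sc}, and the interest is that the manifold is a sphere; compare the
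smaller power savings for products of spheres in \cite{IW}.

The method comes from the work of Zelditch and Zworski \cite{ZZ} on spacings
between phase shifts. They observe that when a function of the radius of the
parallels is used as a coordinate, the leading phase is a linear transform of
the remaining coefficient of the metric. One can therefore decide which phase
makes the exponential sums tractable and then build the surface. They take
phases linear in two parameters, and bound a mean square over the parameters
by counting factorizations $\ell h$, where $\ell$ is a Fourier variable and
$h$ is a difference of angular momenta. We take phases quadratic in the
angular momenta. A mean square over $\ell$ alone then leads to such
factorizations, and no exceptional set of metrics appears.

That parabolas are easier than circles is known in lattice point theory.
Popov \cite{Po} obtained the exponent $1/2$ for a parabola, and Chamizo and
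Pastor \cite{CP} obtained the exponent $d-2$ for rational elliptic
paraboloids, $d\geq3$. Sect.~4 is a variant of these estimates, with real
coefficients of either sign and with the loss required by \eqref{eq:upper}.
What is new here is that parabolas and hyperbolic paraboloids govern the
spectra of smooth closed manifolds. This is the content of
Proposition~\ref{p:2}, on which the Theorem rests.

\section{Spheres with a quadratic action}

We use the coordinates $x=\sin u\,(\cos\theta,\sin\theta)$, $y=\cos u\;\eta$,
where $0\leq u\leq\pi/2$ and $\eta\in\Sp^{d-2}$. Then $z=\sin^2u$ and
\eqref{eq:g} becomes
\begin{equation}\label{eq:polar}
\begin{gathered}
g_{\alpha,\beta}=f^2du^2+g_1+g_2,\qquad f=\alpha(1-z)+\beta z,\\
g_1=\alpha^2z\,d\theta^2,\qquad g_2=\beta^2(1-z)|d\eta|^2 .
\end{gathered}
\end{equation}
For $d=2$ we have $\eta=\pm1$ and $g_2=0$. By \eqref{eq:polar} the analytic
tensor \eqref{eq:g} is positive definite where $0<z<1$. It is also positive
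definite where $z=0$ or $z=1$, since $dz$ vanishes there.

A geodesic with speed $\lambda$ and angular momenta of sizes $\alpha\mu_1$,
$\beta\mu_2$ has radial momentum
$\pm f(\lambda^2-\mu_1^2/z-\mu_2^2/(1-z))^{1/2}$. As in \cite[Sect.~5]{ZZ},
the radial action is linear in $f$. The following computation explains our
choice of $f$. Put
\begin{equation}\label{eq:G}
G(\lambda,\mu)=\frac{\alpha+\beta}2\,\lambda
+\frac{\alpha-\beta}{2\lambda}(\mu_1^2-\mu_2^2)-\alpha\mu_1-\beta\mu_2 .
\end{equation}

\begin{prop}\label{p:1}
For $\mu_1,\mu_2\geq0$ and $\lambda>\mu_1+\mu_2$,
\[
\frac2\pi\int_0^{\pi/2}
\Big(\lambda^2-\frac{\mu_1^2}{z}-\frac{\mu_2^2}{1-z}\Big)_+^{1/2}f\,du
=G(\lambda,\mu).
\]
On this range of $\lambda$ the function $G$ increases from $0$ to $\infty$,
and $\partial_\lambda G\geq\min(\alpha,\beta)$.
\end{prop}

\begin{proof}
Write $\lambda^2z(1-z)-\mu_1^2(1-z)-\mu_2^2z=\lambda^2(z-z_-)(z_+-z)$. The
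left hand side equals
\[
\frac\lambda\pi\int_{z_-}^{z_+}
\Big(\frac\alpha z+\frac\beta{1-z}\Big)\sqrt{(z-z_-)(z_+-z)}\,dz .
\]
The coefficient of $\alpha$ is
\[
\lambda\Big(\frac{z_-+z_+}2-\sqrt{z_-z_+}\Big)
=\frac\lambda2+\frac{\mu_1^2-\mu_2^2}{2\lambda}-\mu_1 ,
\]
and that of $\beta$ follows by exchanging $z$ and $1-z$. Finally, $G$
vanishes at $\lambda=\mu_1+\mu_2$, and
\begin{equation}\label{eq:dG}
\partial_\lambda G=\frac{\alpha+\beta}2
+\frac{\beta-\alpha}2\cdot\frac{\mu_1^2-\mu_2^2}{\lambda^2},
\end{equation}
where $|\mu_1^2-\mu_2^2|\leq\lambda^2$.
\end{proof}

When $d=2$ we may instead let $u$ run over $[0,\pi]$, with $y=\cos u$. Odd
functions of $y$ then lie in the kernel of the transform, a fact familiar
from the construction of Zoll surfaces \cite[Chapter 4]{Bes}. This suggests
the larger family
\begin{equation}\label{eq:odd}
\begin{gathered}
g^\omega_{\alpha,\beta}=(f+\omega(y))^2du^2+\alpha^2\sin^2u\,d\theta^2,\\
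\omega\in C^\infty([-1,1])\ \text{odd},\qquad\omega(1)=0,\qquad f+\omega>0 .
\end{gathered}
\end{equation}
These are smooth metrics on $\Sp^2$, since they differ from
$g_{\alpha,\beta}$ by $(2f\omega+\omega^2)(1-y^2)^{-1}dy^2$, which is smooth
and vanishes at the poles.

\section{Asymptotics of the eigenvalues}

We need the Bohr--Sommerfeld rule with error $O(1/\lambda)$, uniformly in all
quantum numbers. For simple surfaces of revolution such a rule is due to Colin
de Verdi\`ere \cite{CdV}. For our metrics there is a short direct proof in
every dimension: we deform to the round sphere and show that the action is
almost conserved. It combines the Hellmann--Feynman formula with a virial
identity, a standard pairing in quantum mechanical perturbation theory. Both
are cases of the classical formula for the variation of an eigenvalue
\cite{Ber}, which we use in the following form. Our Laplacian is nonnegative.

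\begin{lem}\label{l:1}
Let $g$ be a metric on a closed manifold and let $v$ be real, with
$\Delta v=Ev$ and $\int v^2\,dV=1$. Suppose that $g,v,E$ depend smoothly on a
parameter, and put $h=\dot g$. Then for every smooth function $\rho$,
\[
\dot E=-2E\int\rho v^2dV-\int(h-2\rho g)(\nabla v,\nabla v)\,dV
+\int v^2\,\Delta\big(\rho-\tfrac14\operatorname{tr}h\big)\,dV .
\]
\end{lem}

\begin{proof}
The form $\int(|\nabla v|^2-Ev^2)\,dV$ vanishes at $v$ and is stationary with
respect to variations of $v$. Differentiating it gives
\[
\dot E=-\int h(\nabla v,\nabla v)\,dV
+\frac12\int\operatorname{tr}h\,(|\nabla v|^2-Ev^2)\,dV .
\]
We write $h=(h-2\rho g)+2\rho g$ in the first term, use
$|\nabla v|^2-Ev^2=-\frac12\Delta(v^2)$, and integrate by parts.
\end{proof}

The last term in the lemma is $O(1)$, independently of the eigenfunction.
Pulling $g$ and $v$ back by the flow of a smooth vector field $\Xi$, we see
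that the lemma applies with $h=\mathcal L_\Xi g$ and $\dot E=0$.

We now separate variables. Let $Y_m=\cos m\theta$ for $m\geq0$ and
$Y_m=\sin m\theta$ for $m<0$. Let $Z$ run over a real orthonormal basis of
spherical harmonics on $\Sp^{d-2}$, and let $M_k$ be the number of those of
degree $k$. For $d=2$ these are $Z=\eta^k$, $k=0,1$, up to normalization.
The functions $v_0(u)Y_m(\theta)Z(\eta)$ with fixed $m,Z$ form an invariant
subspace for $\Delta$, which we call a sector, and $L^2$ is the sum of the
sectors.

Within a sector the eigenvalues are simple. Indeed, for two eigenfunctions
with the same eigenvalue and radial parts $v_0,w_0$, the Wronskian
$f^{-1}\sin u\cos^{d-2}u\,(v_0w_0'-w_0v_0')$ is constant and tends to $0$ as
$u\to0$. The eigenvalues and eigenfunctions in a sector therefore depend
smoothly on $\beta$ \cite[Chapter VII]{Ka}. For $\beta=\alpha$ the
eigenfunctions have $v_0=\sin^{|m|}u\,\cos^ku\,P_n(z)$, with $P_n$ a Jacobi
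polynomial of degree $n$, and the eigenvalues are
\begin{equation}\label{eq:round}
\alpha^{-2}K(K+d-1),\qquad K=|m|+k+2n,\quad n=0,1,\dots
\end{equation}

For $d\geq3$ a \emph{label} is a pair $(m,Z)$. For $d=2$ it is an integer
$m$, so that it covers two sectors. To a label we attach
\[
\begin{aligned}
\mu&=(|m|/\alpha,\,0),&\sigma&=1,&&\text{if }d=2,\\
\mu&=(|m|/\alpha,\,(k+\gamma)/\beta),&\sigma&=2,&&\text{if }d\geq3,
\end{aligned}
\]
where $\gamma=(d-3)/2$. By Proposition~\ref{p:1}, for each integer $n\geq0$
there is a unique $\nu=\nu_n(\mu)>\mu_1+\mu_2$ with
\begin{equation}\label{eq:BS}
G(\nu,\mu)=\sigma\big(n+\tfrac12\big).
\end{equation}
We call these numbers, one for each label and each $n$, the \emph{model
frequencies}.

\begin{prop}\label{p:2}
The numbers $\lambda_j$ for the metric $g_{\alpha,\beta}$, counted with
multiplicity, can be matched bijectively with the model frequencies $\nu_j$
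so that
\begin{equation}\label{eq:match}
|\lambda_j-\nu_j|\leq\frac{C}{1+\lambda_j}.
\end{equation}
\end{prop}

\begin{proof}
We keep $\alpha$ fixed and let $\beta$ move from $\alpha$ to its given value.
We follow the eigenvalue $E=\lambda^2$ of a sector which starts at
\eqref{eq:round}, with normalized eigenfunction $v$. All constants are uniform
along this path and independent of $m,Z,n$. Finitely many eigenvalues do not
affect \eqref{eq:match}, so we assume that $K$ is large. The metrics along the
path are uniformly equivalent, and the min-max principle in the sector gives
$\lambda\asymp K$.

Put $p_1=m^2/\alpha^2$ and $p_2=k(k+d-3)/\beta^2$. For a bounded function
$a(u)$, integration in $\theta$ and $\eta$ gives
\begin{equation}\label{eq:ang}
\begin{aligned}
\int a\,z\,g_1(\nabla v,\nabla v)\,dV&=p_1\int av^2dV,\\
\int a\,(1-z)\,g_2(\nabla v,\nabla v)\,dV&=p_2\int av^2dV .
\end{aligned}
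\end{equation}
In particular $0\leq p_1,p_2\leq E$. We use the averages
\[
\langle a\rangle=\frac{\int af^{-1}v^2dV}{\int f^{-1}v^2dV},
\qquad\text{for which}\qquad
\langle f\rangle=\Big(\int f^{-1}v^2dV\Big)^{-1}
\]
lies between $\alpha$ and $\beta$.

First take the smooth vector field
$\Xi=\frac12f\nabla z=f^{-1}\sin u\cos u\,\partial_u$. Then
\[
h=\mathcal L_\Xi g=\frac2f\big((1-2z)f^2du^2+(1-z)g_1-zg_2\big).
\]
With $\rho=(1-2z)/f$ we have $h-2\rho g=2f^{-1}(zg_1-(1-z)g_2)$.
Lemma~\ref{l:1} and \eqref{eq:ang} give
\begin{equation}\label{eq:vir}
E(1-2\langle z\rangle)+p_1-p_2=O(1).
\end{equation}
Next take $h=\partial_\beta g=2zf\,du^2+2\beta^{-1}g_2$ and $\rho=z/f$. Now
\[
h-2\rho g=\frac2f\Big(-zg_1+\frac\alpha\beta(1-z)g_2\Big),
\]
and we obtain
\begin{equation}\label{eq:HF}
\langle f\rangle\lambda\dot\lambda+E\langle z\rangle-p_1
+\frac\alpha\beta p_2=O(1).
\end{equation}
In particular $\lambda\dot\lambda=O(E)$.

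Consider
\[
J(\lambda,\beta)=\frac{\alpha+\beta}2\,\lambda
+\frac{\alpha-\beta}{2\lambda}(p_1-p_2).
\]
We have $\partial_\beta p_2=-2p_2/\beta$ and
$\langle f\rangle=\alpha+(\beta-\alpha)\langle z\rangle$. Hence, by
\eqref{eq:vir},
\begin{align*}
\partial_\lambda J&=\frac{\alpha+\beta}2+\frac{\beta-\alpha}{2E}(p_1-p_2)
=\langle f\rangle+O(E^{-1}),\\
\lambda\,\partial_\beta J&=\frac{E-p_1-p_2}2+\frac\alpha\beta p_2
=E\langle z\rangle-p_1+\frac\alpha\beta p_2+O(1).
\end{align*}
So \eqref{eq:HF} says that the total derivative of $J(\lambda(\beta),\beta)$
is $O(1/K)$. At $\beta=\alpha$ we have $J=\alpha\lambda=\sqrt{K(K+d-1)}$.
Therefore at the end of the path
\[
J=|m|+k+2n+\frac{d-1}2+O(1/K).
\]

For $d\geq3$ we have $p_1=\mu_1^2$ and $p_2=\mu_2^2-\gamma^2/\beta^2$, so this
reads $G(\lambda,\mu)=2n+1+O(1/K)$. For $d=2$ we have $p_2=0$ and it reads
$G(\lambda,\mu)=k+2n+\frac12+O(1/K)$, where $k+2n$ takes every nonnegative
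integer value once. In both cases we have matched $\lambda$ with a model
frequency $\nu$ for which $G(\lambda,\mu)-G(\nu,\mu)=O(1/K)$.

The derivative $\partial_\lambda G$ is at least $\min(\alpha,\beta)$ at $\nu$,
and it equals $\langle f\rangle+O(E^{-1})$ at $\lambda$. By \eqref{eq:dG} it
is monotone on $(0,\infty)$, so it is at least $\frac12\min(\alpha,\beta)$
between the two points. Hence $\lambda-\nu=O(1/K)$.
\end{proof}

\begin{prop}\label{p:3}
For $d=2$, Proposition~\ref{p:2} holds for the metrics \eqref{eq:odd}, with
the same model frequencies.
\end{prop}

\begin{proof}
We follow the path $g^{s\omega}_{\alpha,\beta}$, $0\leq s\leq1$, and write
$F=f+s\omega$. The sectors are now indexed by $m$ alone, and their eigenvalues
are simple as before. It suffices to show that $\dot E=O(1)$ for every nonzero
eigenvalue, since then $\lambda$ moves by $O(1/\lambda)$.

For $\xi\in C^\infty([-1,1])$ we apply Lemma~\ref{l:1} to
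\[
\Xi=-F\xi(y)\nabla y=F^{-1}\xi(y)\sin u\,\partial_u,
\qquad\rho=(y\xi-z\xi')/F .
\]
Here $z=1-y^2$ and $\mathcal L_\Xi g-2\rho g=2F^{-1}\xi'zg_1$. With
$t=1-p_1/E\in[0,1]$ we get
\[
\int\big(y\xi+(y^2-t)\xi'\big)F^{-1}v^2dV=O(E^{-1}),
\]
uniformly for $\xi$ in a bounded subset of $C^\infty$. Every smooth odd
function has the form $yH(y^2)$ with $H\in C^\infty([0,1])$. The equation
$y\xi+(y^2-t)\xi'=yH(y^2)$ is solved by
\[
\xi(y)=\int_0^1H\big(t+w^2(y^2-t)\big)\,dw,
\]
and these solutions are bounded in $C^\infty$ uniformly in $t$. Hence
$\int aF^{-1}v^2dV=O(E^{-1})$ for every fixed smooth odd function $a(y)$.

Finally, Lemma~\ref{l:1} with $h=2\omega F\,du^2$ and $\rho=\omega/F$ gives
\[
\dot E=-2\int\Big(E\omega-p_1\frac\omega z\Big)F^{-1}v^2dV+O(1).
\]
Both $\omega$ and $\omega/z$ are smooth and odd, and $p_1\leq E$. So
$\dot E=O(1)$.
\end{proof}

\section{Exponential sums}

We write $e(t)=e^{2\pi it}$, $\psi(t)=t-\lfloor t\rfloor-\frac12$, and $\|t\|$
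for the distance from $t$ to $\Z$. Fix $b\neq0$ and $c>0$, and let
\[
W_b(\ell)=\sup_{I,\,t}\Big|\sum_{n\in I\cap\Z}
e\Big(\frac{\ell bn^2}\lambda+tn\Big)\Big|,
\]
where $t\in\R$ and $I$ runs over the subintervals of $[0,c\lambda]$. A single
$W_b(\ell)$ can be of size $\lambda$, but there is almost square root
cancellation on average over $\ell\leq L$, however small $L$ is.

\begin{prop}\label{p:4}
Uniformly for $1\leq L\leq\lambda$,
\[
\frac1L\sum_{1\leq\ell\leq L}W_b(\ell)^2\leq\lambda D(\lambda)^{1+o(1)},
\qquad\lambda\to\infty .
\]
\end{prop}

\begin{proof}
Put $w(j)=\min(\lambda,\|2bj/\lambda\|^{-1})$. We square the sum, group the
terms by the difference $h$ of the two indices, and sum the geometric series.
This is Weyl's differencing, and it gives
\[
W_b(\ell)^2\leq C\lambda+C\sum_{1\leq h\leq c\lambda}w(\ell h).
\]
If $\tau(j)$ denotes the number of divisors of $j$, it follows that
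\begin{equation}\label{eq:weyl}
\sum_{\ell\leq L}W_b(\ell)^2\leq CL\lambda
+C\sum_{1\leq j\leq cL\lambda}\tau(j)w(j).
\end{equation}
We split the range of $j$ into $O(L)$ blocks of length at most
$\lambda/(4|b|)$. In one block the points $2bj/\lambda$ are separated by
$2|b|/\lambda$ modulo $1$. Therefore
\begin{equation}\label{eq:w}
\sum_{j\leq cL\lambda}w(j)\leq CL\lambda\log\lambda .
\end{equation}

Since $j$ can be of size $\lambda^2$, the pointwise bound for $\tau$ would lose
$D(\lambda)^{2+o(1)}$. We use a high moment instead. Let $\tau_r(j)$ count the
ordered factorizations of $j$ into $r$ factors. Any two factorizations have a
common refinement, so $\tau_r\tau_{r'}\leq\tau_{rr'}$. For every integer
$p\geq1$ this gives
\[
\sum_{j\leq T}\tau(j)^p\leq\sum_{j\leq T}\tau_{2^p}(j)
\leq T(1+\log T)^{2^p-1}.
\]
By H\"older's inequality, \eqref{eq:w} and $w\leq\lambda$, for large $\lambda$,
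\[
\sum_{j\leq cL\lambda}\tau(j)w(j)
\leq\Big(\sum w\Big)^{1-1/p}\Big(\sum\tau^pw\Big)^{1/p}
\leq CL\lambda\log\lambda\,\big(\lambda(3\log\lambda)^{2^p}\big)^{1/p},
\]
with $C$ independent of $p$. Take the largest $p$ with
$2^p\leq\log\lambda/(\log\log\lambda)^2$. Then
$(3\log\lambda)^{2^p}=\lambda^{o(1)}$ and $p\sim\log\log\lambda/\log2$, so the
last factor is $D(\lambda)^{1+o(1)}$. Fixed powers of $\log\lambda$ are
$D(\lambda)^{o(1)}$, and \eqref{eq:weyl} gives the result.
\end{proof}

\begin{prop}\label{p:5}
Let $s\in\{1,2\}$, and fix $a_i>0$ and $b_i\neq0$ for $1\leq i\leq s$. For
intervals $I_i\subset[0,c\lambda]$ and $T\in\R$ put
\[
\Omega=\Big\{n\in\Z^s:\ n_i\in I_i,\ \sum_i a_in_i\leq T\Big\}.
\]
Then, uniformly in $I_i$, $T$ and $t_0,\dots,t_s\in\R$,
\[
\Big|\sum_{n\in\Omega}\psi\Big(t_0+\sum_{i=1}^s
\Big(\frac{b_in_i^2}\lambda+t_in_i\Big)\Big)\Big|
\leq\big(\lambda D(\lambda)^{1+o(1)}\big)^{s/2}.
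\]
\end{prop}

\begin{proof}
Let $P(n)$ be the argument of $\psi$, and let
$S_\ell=\sum_{n\in\Omega}e(\ell P(n))$. The inequalities of Erd\H os--Tur\'an
and Koksma \cite[Chapter 2, Theorems 2.5 and 5.1]{KN} give, with an absolute
constant,
\begin{equation}\label{eq:ET}
\Big|\sum_{n\in\Omega}\psi(P(n))\Big|
\leq C\frac{\#\Omega}\lambda+C\sum_{1\leq\ell\leq\lambda}\frac{|S_\ell|}\ell .
\end{equation}
We may assume that $0\leq T\leq C\lambda$. Let $\chi$ be the continuous
function which is $1$ on $[-T,T]$, is $0$ outside $[-T-1,T+1]$, and is linear
in between. Then $|\hat\chi(\xi)|\leq C\min(\lambda,|\xi|^{-1},|\xi|^{-2})$,
so $\|\hat\chi\|_{L^1}\leq C\log\lambda$. Replacing the condition
$\sum a_in_i\leq T$ in $S_\ell$ by the weight $\chi(\sum a_in_i)$ affects
$O(\lambda^{s-1})$ terms. Fourier inversion of $\chi$ then separates the
variables and changes only the linear parts of the phases. Hence
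\[
|S_\ell|\leq C\lambda^{s-1}+C\log\lambda\prod_{i=1}^sW_{b_i}(\ell).
\]
Since $s\leq2$, the Cauchy--Schwarz inequality and Proposition~\ref{p:4} give
\[
\sum_{L/2<\ell\leq L}\frac1\ell\prod_{i=1}^sW_{b_i}(\ell)
\leq\big(\lambda D(\lambda)^{1+o(1)}\big)^{s/2},\qquad1\leq L\leq\lambda .
\]
There are $O(\log\lambda)$ dyadic ranges in \eqref{eq:ET}. The remaining terms
contribute $O(\lambda^{s-1}\log\lambda)$, and $s-1\leq s/2$.
\end{proof}

\section{Counting the model frequencies}

From now on $\alpha\neq\beta$. Let $N_0(\lambda)$ be the number of model
frequencies which do not exceed $\lambda$.

\begin{prop}\label{p:6}
There is a constant $c_0$ such that $N_0(\lambda)-c_0\lambda^d$ satisfies the
bound \eqref{eq:upper}.
\end{prop}

\begin{proof}
By \eqref{eq:BS}, a label with $\mu_1+\mu_2\leq\lambda$ contributes
$\lfloor G(\lambda,\mu)/\sigma+\frac12\rfloor$ to $N_0(\lambda)$, and the other
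labels contribute nothing. Summing over the former,
\begin{equation}\label{eq:split}
N_0(\lambda)=\frac1\sigma\sum G(\lambda,\mu)
-\sum\psi\Big(\frac{G(\lambda,\mu)}\sigma+\frac12\Big).
\end{equation}

We start with the second sum, treating $m\geq0$ and $m<0$ separately. By
\eqref{eq:G} the argument of $\psi$ is a quadratic polynomial in $n_1=|m|$
and, if $d\geq3$, in $n_2=k$. It has the form required in
Proposition~\ref{p:5}, with
\[
b_1=\frac{\alpha-\beta}{2\sigma\alpha^2},\qquad
b_2=\frac{\beta-\alpha}{2\sigma\beta^2},\qquad
a_1=\frac1\alpha,\qquad a_2=\frac1\beta .
\]
For $d=2$ we apply that proposition with $s=1$. For $d\geq3$ the pair $(m,k)$
occurs $M_k$ times, and $M_k$ is nondecreasing and $O(\lambda^{d-3})$ for
$k\leq\beta\lambda$. Partial summation in $k$ and the case $s=2$ bound the sum
by $\lambda^{d-2}D(\lambda)^{1+o(1)}$.

It remains to show that the first term of \eqref{eq:split} is
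$c_0\lambda^d+O(\lambda^{d-2})$. Let $G_+$ equal $G$ where
$\mu_1+\mu_2\leq\lambda$, and $0$ elsewhere. For $d\geq3$ we claim that
\begin{equation}\label{eq:smooth}
\sum G(\lambda,\mu)=\frac1{(d-3)!}\sum_{m\in\Z}\ \sum_{\kappa\in\gamma+\Z}
|\kappa|^{d-3}G_+\Big(\lambda,\frac{|m|}\alpha,\frac{|\kappa|}\beta\Big)
+O(\lambda^{d-2}).
\end{equation}
For $d=3$ this holds with no error, since $M_0=1$ and $M_k=2$ for $k\geq1$.
For $d\geq4$ and $\kappa=k+\gamma\leq\beta\lambda$ we have
\[
M_k=\frac{2\kappa}{(d-3)!}\prod_{i=1}^{d-4}(k+i)
=\frac{2\kappa^{d-3}}{(d-3)!}+O(\lambda^{d-5}),
\]
because the factors $k+i$ are placed symmetrically about $\kappa$ (the error
is zero for $d=4,5$). As $G_+=O(\lambda)$, these errors add up to
$O(\lambda^{d-2})$. The extra terms with $|\kappa|<\gamma$ add up to
$O(\lambda^2)$. This proves \eqref{eq:smooth}.

By homogeneity the main term in \eqref{eq:smooth} is
$\lambda^{d-2}\sum\Phi(m/\lambda,\kappa/\lambda)$ for a fixed function $\Phi$.
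This function is a polynomial on each of four triangles and zero outside
them, and it is Lipschitz since $G$ vanishes at $\lambda=\mu_1+\mu_2$. We
compare $\Phi(m/\lambda,\kappa/\lambda)$ with the mean of
$\Phi(\cdot/\lambda)$ over the unit square centred at $(m,\kappa)$. The
difference is $O(\lambda^{-1})$ for the $O(\lambda)$ squares which meet an
edge of a dilated triangle. It is $O(\lambda^{-2})$ for the other
$O(\lambda^2)$ squares in the support. Thus
$\sum\Phi(m/\lambda,\kappa/\lambda)=\lambda^2\int\Phi+O(1)$, as required. For
$d=2$ the first term of \eqref{eq:split} is $\lambda\sum\Phi(m/\lambda)$ with
$\Phi(t)=G_+(1,|t|/\alpha,0)$, and the same comparison on unit intervals
gives $\lambda^2\int\Phi+O(1)$.
\end{proof}

For the lower bounds we construct model frequencies of high multiplicity.

\begin{prop}\label{p:7}
Let $\alpha\neq\beta$ be positive integers. There are $c_1>0$ and a sequence of
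$\lambda\to\infty$ such that $\lambda$ occurs among the model frequencies at
least $c_1\lambda^{1/2}$ times if $d=2$, and at least
$\lambda^{d-2}D(\lambda)^{1-o(1)}$ times if $d\geq3$.
\end{prop}

\begin{proof}
By Proposition~\ref{p:1} and \eqref{eq:BS}, we have to find labels with
$\mu_1+\mu_2<\lambda$ and $G(\lambda,\mu)\in\sigma(\Z+\frac12)$.

For $d=2$ let $q$ be a positive integer. Take $\lambda=4|\alpha-\beta|q^2$ and
$m=2\alpha qj$, with $j$ odd and $|j|<2q$. Then $\mu_1<\lambda$ and
$G(\lambda,\mu)\equiv\pm j^2/2\equiv\frac12\pmod1$. This gives $2q$ labels.

Let $d\geq3$. We put
\[
(\lambda_*,\kappa_*)=\Big(\frac2{\alpha+\beta},\,0\Big)\quad(d\text{ odd}),
\qquad
(\lambda_*,\kappa_*)=\Big(\frac1{2\beta},\,-\frac12\Big)\quad(d\text{ even}),
\]
so that $\kappa_*\in\gamma+\Z$. In both cases the rational numbers
\[
A_1=\frac{(\alpha+\beta)\lambda_*}2,\qquad
A_2=\frac{\alpha-\beta}{8\beta^2\lambda_*}
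\]
satisfy
\begin{equation}\label{eq:base}
A_1-4\kappa_*^2A_2-\kappa_*=1 .
\end{equation}
Fix a positive multiple $B$ of $2\beta$ for which $BA_1$ and $BA_2$ are even
integers. Let $q$ be the product of the first $r$ primes congruent to $1$
modulo $B$, and let $\lambda=q\lambda_*$. By the prime number theorem for
progressions, $\log q\sim r\log r$ as $r\to\infty$. Hence
$2^r=D(\lambda)^{1+o(1)}$.

For integers $i,j$ put
\begin{gather*}
\mu_1=B(i+j),\qquad\mu_2=\kappa_*/\beta+B(i-j),\\
U=2\beta(\mu_1+\mu_2)=2\kappa_*+4\beta Bi,\qquad
V=2\beta(\mu_1-\mu_2)=-2\kappa_*+4\beta Bj .
\end{gather*}
We require $\lambda/2\leq\mu_1+\mu_2\leq3\lambda/4$ and
$0\leq\mu_1-\mu_2\leq\lambda/4$. This confines each of $i$ and $j$ to an
interval of length $\delta q$, where $\delta=\lambda_*/(8B)$. For large $r$
both $m=\alpha\mu_1$ and $k=\beta\mu_2-\gamma$ are then positive integers, and
$k\asymp\lambda$. So each pair $(i,j)$ gives $M_k\asymp\lambda^{d-3}$ labels,
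and different pairs give different labels. By \eqref{eq:G},
\[
G(\lambda,\mu)=A_1q+A_2\frac{UV}q-\kappa_*-\alpha B(i+j)-\beta B(i-j).
\]
Suppose that $q$ divides the integer $UV$. Since $q\equiv1\pmod B$, we have
$UV/q\equiv UV\equiv-4\kappa_*^2\pmod B$. By \eqref{eq:base} and the choice of
$B$, the number $G(\lambda,\mu)$ is then an odd integer.

It remains to count the pairs with $q\mid UV$. Write $q=q_1q_2$, where $q_1$
has $\lfloor r/2\rfloor$ prime factors, and let $\varphi$ be Euler's function.
As $q$ is squarefree and prime to $4\beta B$, inclusion and exclusion shows
that $\gcd(U,q)=q_1$ for $\delta\varphi(q_2)+O(2^r)$ values of $i$. Also
$q_2\mid V$ for $\delta q_1+O(1)$ values of $j$. Both $q_1$ and $\varphi(q_2)$
are at least $\lfloor r/2\rfloor!$, so the error terms are negligible. For
large $r$ we obtain at least
\[
\tfrac12\delta^2q_1\varphi(q_2)\geq\tfrac12\delta^2\varphi(q)
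\geq\frac{\delta^2q}{2(r+1)}
\]
pairs. Different choices of $q_1$ give disjoint sets of pairs, and there are
at least $2^r/(r+1)$ choices. The total number of pairs is therefore at least
$\lambda D(\lambda)^{1-o(1)}$.
\end{proof}

\begin{proof}[Proof of the Theorem]
By Propositions~\ref{p:2} and~\ref{p:3} there is a constant $C$ such that, for
large $\lambda$,
\[
N_0(\lambda-C/\lambda)\leq N(\lambda)\leq N_0(\lambda+C/\lambda).
\]
Moving $\lambda$ by $O(1/\lambda)$ changes $\lambda^d$ by $O(\lambda^{d-2})$.
Proposition~\ref{p:6} thus shows that $N(\lambda)-c_0\lambda^d$ satisfies
\eqref{eq:upper}. By Weyl's law,
$c_0=(2\pi)^{-d}\omega_d\operatorname{Vol}(X)$, and \eqref{eq:upper} follows.

Multiplying $\alpha$, $\beta$ and $\omega$ by $t>0$ multiplies the metric by
$t^2$ and replaces $R(\lambda)$ by $R(t\lambda)$. This does not affect
\eqref{eq:lower}, so we may assume that $\alpha$ and $\beta$ are integers. If
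a large $\lambda$ is a model frequency of multiplicity $Q$, then
\eqref{eq:match} gives, after increasing $C$,
\[
R(\lambda+C/\lambda)-R(\lambda-C/\lambda)\geq Q-O(\lambda^{d-2}).
\]
Along the sequence of Proposition~\ref{p:7} we have $\lambda^{d-2}=o(Q)$, so
eventually $|R|\geq Q/3$ at one of these two points. Together with
\eqref{eq:upper} this proves \eqref{eq:lower}.
\end{proof}

\begin{rem}
For $d=2$, $\alpha=1$, $\beta=2$ the metric is
$(1+\sin^2u)^2du^2+\sin^2u\,d\theta^2$, and
\[
N(\lambda)=\tfrac53\lambda^2+O_\epsilon(\lambda^{1/2+\epsilon}).
\]
For $d=3$ and the same parameters,
$N(\lambda)=\lambda^3+O_\epsilon(\lambda^{1+\epsilon})$. Neither exponent can
be lowered. We have not proved lower bounds for irrational $\alpha/\beta$.
\end{rem}

\end{document}
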